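# Compressible Distributions under Fourier and Hadamard Sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately a vector with independent and identically distributed entries can be reconstructed from a random subset of its Fourier or Walsh–Hadamard coefficients. For every source with a finite logarithmic moment, every undersampling ratio and every positive noise level, the normalized mutual information converges to the minimum of an explicit function of one variable. When the variance is finite, the minimizer gives the limiting Bayes risk away from phase transitions. This proves, for the standard fast transforms, the formula that the replica method predicts for uniformly random orthogonal matrices. It holds on every finite abelian group, hence for every transform length, and requires neither random signs nor a high-noise condition. With noise, Fourier encoders are strictly more accurate than Gaussian ones. Without noise, they attain the zero-noise limit of the Gaussian risk for every density with finite variance and entropy. The proof compares a transform with the smaller transforms from which it is assembled.

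## I. Introduction

How much of a random vector survives undersampling? Gribonval, Cevher and Davies [1] posed this question for vectors with independent and identically distributed (iid) entries. They compared least squares, $\ell^1$ minimization and a sparse oracle under a Gaussian encoder, and found that several popular "sparse priors" are poor models for compressed sensing. Two questions remain. What does the *best* decoder achieve? Does the answer persist for the encoders that instruments implement?

*Gaussian encoders.* Here the first question is settled. Information dimension governs stable recovery [2], and the limiting Bayes risk is given by a scalar variational formula [3], [4]. The proofs rely on the independence of the matrix entries.

*Fast encoders.* Magnetic resonance imaging measures Fourier coefficients, and single-pixel cameras commonly measure Hadamard coefficients. Experiments have long suggested that these encoders obey the laws found for fully random matrices [5], [8]. However, a subsampled transform of length $N$ involves at most $N$ binary random choices and is not rotationally invariant. Existing universality theorems describe particular algorithms, which need not be optimal.

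This paper determines the optimal performance of fast encoders.

### A. Sources, encoders and the Bayes risk

Let $G$ be a finite abelian group of order $N$, with characters $\chi_\omega$, $\omega\in\widehat G$. The group $\mathbb Z_N$ gives the discrete Fourier transform, $\mathbb Z_{N_1}\times\mathbb Z_{N_2}$ its two-dimensional version, and $\mathbb Z_2^n$ the Walsh–Hadamard transform.

**Definition 1 (Fourier encoder).** To a pair $\{\omega,-\omega\}$ attach the rows $\sqrt{2/N}\,\mathrm{Re}\,\chi_\omega$ and $\sqrt{2/N}\,\mathrm{Im}\,\chi_\omega$, or the single row $\chi_\omega/\sqrt N$ if $\omega=-\omega$. These rows form an orthonormal basis of $\mathbb R^G$. The *Fourier encoder* $\Phi$ with undersampling ratio $\delta\in(0,1)$ keeps the rows of each pair with probability $\delta$, independently across pairs.

Let $x\in\mathbb R^G$ have iid entries distributed as a nonconstant random variable $X$. We observe
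$$y=\Phi x+\sigma w,$$
where $w$ is standard Gaussian and $\Phi,x,w$ are independent.

**Definition 2 (Information and risk).** The normalized information and Bayes risk are
$$i_G=\frac1N I(x;y\mid\Phi),\qquad R_G=\frac1N\,\mathbb E\big\|x-\mathbb E[x\mid y,\Phi]\big\|_2^2 .$$

We express both through the scalar observation $\sqrt a\,X+W$, with $W\sim\mathcal N(0,1)$. Write $I(a)$ for its mutual information with $X$, in nats, and $\mathrm{mmse}(a)$ for its minimum mean squared error. For finite variance, $I'=\mathrm{mmse}/2$ [21].

### B. Structure of the paper

Section II states the results, summarizes them in Table I and relates them to earlier work. Section III gives an upper bound on the information. Sections IV and V give the matching lower bound. All proofs are in the Appendix.

## II. Main results

There are four conclusions for compressed sensing.

1. The optimal error of a Fourier encoder is found by minimizing a function of one variable, which does not depend on the group.
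2. Without noise, a density with finite variance and entropy is as compressible for Fourier encoders as the Gaussian theory predicts.
3. With noise, Fourier encoders are strictly better than Gaussian encoders of the same power.
4. Under independent random selection of rows, no orthonormal basis is asymptotically more informative.

All limits are along an **arbitrary** sequence of finite abelian groups with $N\to\infty$.

### A. Noisy measurements

Let $\mathrm{kl}(\delta\|r)=\delta\log\frac\delta r+(1-\delta)\log\frac{1-\delta}{1-r}$, and define
$$\Psi_\sigma(a)=I(a)+\tfrac12\,\mathrm{kl}(\delta\,\|\,\sigma^2a),\qquad 0<a<\sigma^{-2}.$$

**Theorem 1 (Information and risk of Fourier encoders).** *Let $\sigma>0$ and $\mathbb E\log(1+|X|)<\infty$.*

1. *We have $i_G\to\min_a\Psi_\sigma(a)$.*
2. *Suppose $\mathbb EX^2<\infty$. If $\Psi_\sigma$ has a unique minimizer $a_\sigma$, then*
$$R_G\to\mathrm{mmse}(a_\sigma).$$
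*With either of $\delta,\sigma$ fixed, uniqueness fails for at most countably many values of the other.*

For comparison, consider the Gaussian encoder with $\mathcal N(0,1/N)$ entries, whose rows have unit mean square norm. Put
$$\Psi_0(a)=I(a)-\tfrac\delta2\log a .$$
Under moment conditions, for instance compact support, its risk tends to $\mathrm{mmse}(a_\sigma^{\rm g})$ whenever $\Psi_0(a)+\sigma^2a/2$ has a unique minimizer $a_\sigma^{\rm g}$ [4].

**Corollary 1.** *Let $\sigma>0$ and $\mathbb EX^2<\infty$. When both minimizers are unique, $\mathrm{mmse}(a_\sigma)<\mathrm{mmse}(a_\sigma^{\rm g})$.*

### B. Noiseless measurements

**Theorem 2 (Compressibility under Fourier sampling).** *Let $\mathbb EX^2<\infty$.*

1. *Suppose $X$ has a density with finite differential entropy. For all but countably many $\delta$, the function $\Psi_0$ has a unique minimizer $a_0$. For each such $\delta$, at $\sigma=0$,*
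$$R_G\to\mathrm{mmse}(a_0)=\delta/a_0 .$$
*This is also the limit of $\mathrm{mmse}(a_\sigma^{\rm g})$ as $\sigma\to0$.*
2. *If $\delta$ exceeds the lower information dimension $\liminf_{a\to\infty}2I(a)/\log a$, then*
$$\lim_{\sigma\to0}\limsup_{N\to\infty}R_G=0 .$$

**Example 1.** Part 1 covers the Laplace and generalized Gaussian distributions studied in [1], and the generalized Pareto distributions of finite variance. For centered $X$, least squares has relative squared error $1-\delta$. The optimal relative error is $\delta/(a_0\mathbb EX^2)$. It is strictly smaller unless $X$ is Gaussian, because otherwise $\mathrm{mmse}(a)<\mathbb EX^2/(1+a\mathbb EX^2)$.

**Example 2.** Let $X$ be standard Gaussian with probability $\rho<\delta$, and zero otherwise. Then $a\,\mathrm{mmse}(a)\to\rho$ as $a\to\infty$, and $a_\sigma\to\infty$ as $\sigma\to0$. Stationarity of $\Psi_\sigma$ reads
$$a_\sigma\,\mathrm{mmse}(a_\sigma)=\frac{\delta-\sigma^2a_\sigma}{1-\sigma^2a_\sigma}.$$
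The limiting risk is therefore asymptotic to $\sigma^2\rho(1-\rho)/(\delta-\rho)$. Recovery is stable at every sampling ratio above the fraction of nonzero entries.

**Table I. Limiting risk of Fourier encoders, for finite variance and away from phase transitions**

| Setting | Limiting risk | Gaussian formula |
|---|---|---|
| $\sigma>0$ | $\mathrm{mmse}(a_\sigma)$ | strictly larger |
| $\sigma=0$, density with finite entropy | $\delta/a_0$ | the same |
| $\sigma=0$, $\delta$ above the lower information dimension | $0$ | the same |

### C. Random gains

Subsampling is a special case of random filtering. Given an even function $s:\widehat G\to[0,\infty)$, multiply each coefficient at frequency $\pm\omega$ by $\sqrt{s_\omega}$ and add standard Gaussian noise. We call $s_\omega$ the *gain*. The resulting information is
$$\mathcal I(\Sigma)=I(x;\Sigma^{1/2}x+w),$$
where $\Sigma$ is the convolution matrix with eigenvalues $s_\omega$.

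For a bounded random variable $S\ge0$, define
$$\Gamma(a)=\sup_{b>0}\frac12\,\mathbb E\log\frac{b+S}{b+a},\qquad \Psi_*=\inf_{a>0}\{I(a)+\Gamma(a)\}.$$

**Theorem 3 (General formula).** *Suppose $\mathbb E\log(1+|X|)<\infty$, and let the gains of the pairs $\{\omega,-\omega\}$ be independent copies of $S$. Then $\mathbb E\,\mathcal I(\Sigma)/N\to\Psi_*$.*

### D. Relation to earlier work

The stationarity equations of this formula are
$$\mathrm{mmse}(a)=\frac1{a+b}=\mathbb E\frac1{b+S}.$$
They were derived by the replica method for rotationally invariant encoders by Takeda, Uda and Kabashima [6], and by Tulino, Caire, Verdú and Shamai [7]. Ma, Yuan and Ping [8] observed agreement for partial Fourier matrices. Rigorous results for invariant ensembles include certain matrix products [9] and a high-temperature regime [10]. Fourier encoders do not belong to these ensembles.

For structured matrices, Dudeja, Sen and Lu [11] proved universality of strongly convex regularized least squares, using random signs. Related results cover message passing [12]. These describe efficient estimators, and even for Gaussian encoders there are regimes in which efficient estimators are conjectured to miss the Bayes risk [13]. Theorem 1 includes such regimes. Also related are the limiting spectrum of random Fourier submatrices [14] and the source-dependent selection of Hadamard rows by polarization [15]. To our knowledge, the formulas above have not been proved before for Fourier or Hadamard encoders.

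Several ideas in the proof have precedents:

- Nesting and influence estimates are inspired by work on Reed–Muller codes [16], [17].
- Deducing Gaussian behavior from near equality after mixing independent copies is in the spirit of Geng and Nair [18].
- Section V follows the philosophy of adaptive interpolation [19] and of Mourrat's contact-point arguments [20].

## III. Limits of randomly sampled orthonormal bases

The upper bound needs no Fourier structure and holds in every dimension.

**Proposition 1.** *Let $\mathbb EX^2<\infty$. Partition any orthonormal basis of $\mathbb R^N$ into blocks, and give the blocks independent gains distributed as $S$. Then $\mathbb E\,\mathcal I(\Sigma)\le N\Psi_*$.*

The lower bound will pass through channels with deterministic but unequal gains. These cannot lower the value of the variational problem.

**Lemma 1.** *Every positive definite $N\times N$ matrix $\Sigma$ satisfies $\mathcal I(\Sigma)+\operatorname{tr}\Gamma(\Sigma)\ge N\Psi_*$.*

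## IV. Nested transforms and the posterior variance

In this section and the next we make an assumption that Appendix F removes.

**(A)** The source is bounded and centered. Moreover $S=\psi(Z)$ with $Z\sim\mathcal N(0,1)$, where $\psi$ is smooth, $\psi,\psi',\psi''$ are bounded, $\psi'>0$, and $\inf\psi>0$.

Write
$$\xi_\omega=N^{-1/2}\sum_g\overline{\chi_\omega(g)}\,x_g,\qquad C_{\omega\omega'}=\operatorname{Cov}(\xi_\omega,\xi_{\omega'}\mid\text{observations and gains}).$$
The covariance is Hermitian. Brackets $\langle\cdot\rangle$ denote an average over frequencies.

### A. Towers

Let $H<G$ have index $K$, and let $\pi:\widehat G\to\widehat H$ be restriction. For coset representatives $g_j$, $j\in G/H$,
$$\xi_\alpha=K^{-1/2}\sum_j\overline{\chi_\alpha(g_j)}\,\xi^j_{\pi\alpha},$$
where $\xi^j$ is the transform of $h\mapsto x_{g_j+h}$.

If the gain $s_\alpha$ depends only on $\pi\alpha$, then $\Sigma$ is block diagonal over the cosets. Given the gains, the experiment then consists of $K$ independent experiments on $H$, and
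$$C_{\alpha\beta}=\frac1K\sum_j\overline{\chi_\alpha(g_j)}\,\chi_\beta(g_j)\,C^j_{\pi\alpha,\pi\beta}.\tag{1}$$

**Definition 3 (Tower).** A *tower* is a sequence $G_0<G_1<\cdots$ of constant index $K\ge4$, with a partition of each $\widehat G_n$ into symmetric sets of uniformly bounded size, called *cells*, such that:

- the preimage under $\pi$ of each cell is a union of cells, its *children*;
- all but at most two cells of each level are *regular*, meaning that $\pi$ maps each child bijectively onto the cell.

**Example 3.** We use two kinds of towers.

1. For a prime $p$, take $G_n=\mathbb Z_p^{2n}$, with cells $\{\omega,-\omega\}$.
2. For odd $B$, take $G_n=\mathbb Z_{B4^n}$. Write $\omega=kB+l$ with $k\in\mathbb Z_{4^n}$ and $|l|<B/2$. A cell consists of the frequencies with a given $\{k,-k\}$. It is regular unless $2k=0$.

A *profile* is a positive even function $a$ on some $\widehat G_M$, lifted by $\pi$ to all later levels. Give the cells of level $n\ge M$ independent standard Gaussian variables $\mathbf Z=(Z_c)$. Let $c(\omega)$ be the cell of $\omega$, and for $\tau\in[0,1]$ set
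$$s_\omega=(1-\tau)a_\omega+\tau\psi(Z_{c(\omega)}),\qquad F_n(\tau,a)=\frac{\mathbb E\,\mathcal I(\Sigma)}{|G_n|}.\tag{2}$$

**Lemma 2 (Sharing gains loses information).** *On any group, partition the frequencies into symmetric cells $d$, and group the cells into families $f(d)$. In (2), use*
$$Z_d^u=\sqrt{1-u}\,Z_{f(d)}+\sqrt u\,Z_d',$$
*where the variables on the right are independent standard Gaussians. Then*
$$\frac{d}{du}\mathbb E\,\mathcal I=\frac{\tau^2}4\sum_{\substack{d\ne d'\\ f(d)=f(d')}}\mathbb E\Big[\psi'(Z_d^u)\psi'(Z_{d'}^u)\sum_{\alpha\in d,\ \beta\in d'}|C_{\alpha\beta}|^2\Big]\ge0.\tag{3}$$

Taking the children of each cell as a family gives $F_n\le F_{n+1}$. The sequence is bounded, so it has a limit $F(\tau,a)$.

### B. Consequences of a vanishing increment

Since $F_{n+1}-F_n\to0$, the covariances in (3) are small on average. By (1), they measure differences between the posterior covariances of independent copies. This leads to the central result: each Fourier coefficient responds to its own gain as a Gaussian variable would.

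**Proposition 2.** *Fix $\tau\in(0,1)$, a profile $a$ and $\kappa>0$. There are $\lambda_n\in[0,\kappa]$ and numbers $b_\omega\ge0$, depending on $n$, with the following property. In the level-$n$ experiment with profile $a+\lambda_n$, the functions $v_\omega(z)=\mathbb E[C_{\omega\omega}\mid Z_{c(\omega)}=z]$ satisfy*
$$\Big\langle\mathbb E\Big|v_\omega(Z)-\frac1{b_\omega+(1-\tau)a_\omega+\tau\psi(Z)}\Big|\Big\rangle\to0 .$$

## V. From towers to all transform lengths

Proposition 2 links the derivatives of $F$ in $\tau$ and in $a$. Following an optimal profile from $\tau=0$ to $\tau=1$ then gives the lower bound.

**Proposition 3.** *Under (A), every tower satisfies $\lim_nF_n(1,a)\ge\Psi_*$. The left side does not depend on $a$.*

A group of prime order has no useful subgroup. Instead, we make the gains constant on frequency bands, after which the length of the transform hardly matters.

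**Lemma 3 (Changing the length).** *Let $q:\mathbb R/\mathbb Z\to[0,s_+]$ be even, and constant between consecutive points of $(\mathbb Z+\frac12)/L$. Let $\Sigma_N$ be the circulant matrix with eigenvalues $q(\omega/N)$. Then*
$$\limsup_{N\to\infty}\Big|\frac{\mathcal I(\Sigma_N)}N-\frac{\mathcal I(\Sigma_{BL})}{BL}\Big|=O(B^{-1/4}),$$
*with a constant depending only on $s_+$ and $\operatorname{Var}X$.*

## VI. Concluding discussion

For iid sources, the scalar function $I(a)$ determines what can be recovered from randomly sampled Fourier data. The arithmetic of the transform length disappears in the limit. The study of compressible distributions begun in [1] can therefore be carried out for fast encoders with the same scalar tools as for Gaussian ones.

Several matters remain open. The proof gives no convergence rate and no efficient decoder. The information formula covers infinite variance, but the risk statements do not. Dependent sources and variable-density sampling, both relevant to images, would require a formula with more than one scalar parameter.

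## Appendix

### A. Calculus for Gaussian channels

We use the following standard facts [21], [22]. For finite variance, $\mathcal I$ is concave on positive semidefinite matrices. Its gradient is half the expected posterior covariance, which decreases with $\Sigma$. In particular, with $\|\cdot\|_*$ the nuclear norm,
$$|\mathcal I(\Sigma)-\mathcal I(\Sigma')|\le\tfrac12\operatorname{Var}(X)\,\|\Sigma-\Sigma'\|_*.\tag{4}$$
For bounded $X$ and an even perturbation $h$ of the gains,
$$\partial_h\mathcal I=\frac12\sum_\omega h_\omega\,\mathbb EC_{\omega\omega},\qquad \partial_h\,\mathbb EC_{\omega\omega}=-\sum_{\omega'}h_{\omega'}\,\mathbb E|C_{\omega\omega'}|^2.\tag{5}$$
Monotonicity and the obvious unbiased estimator give
$$\mathrm{mmse}(\max s)\le\mathbb EC_{\omega\omega}\le1/s_\omega.\tag{6}$$

To couple different gains, observe each real coefficient $\zeta$ through the path $t\zeta+W(t)$, up to a time equal to its gain, using independent Brownian motions. The endpoint is a sufficient statistic, and larger gains give larger $\sigma$-fields.

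**Lemma 4.** *Let $X$ be bounded and centered, and let the gains be deterministic and lie in a fixed compact subset of $(0,\infty)$. The constants below do not depend on $G$.*

1. *We have $\mathbb EC_{\alpha\beta}=0$ for $\alpha\ne\beta$, and $\mathbb E\,C_{\alpha\beta}\overline{C_{\alpha\gamma}}=0$ for $\beta\ne\gamma$.*
2. *Each $C_{\alpha\beta}$ is bounded in every $L^p$, $p<\infty$. Raise the gains by $\varepsilon\le1$ on a symmetric set $\Lambda$ of bounded size, and call the new covariance $C^\varepsilon$. Then $\|C^\varepsilon_{\alpha\beta}-C_{\alpha\beta}\|_p=O(\sqrt\varepsilon)$. If $\mathcal F$ denotes the original observations,*
$$C_{\alpha\beta}-\mathbb E[C^\varepsilon_{\alpha\beta}\mid\mathcal F]=\varepsilon\sum_{\gamma\in\Lambda}C_{\alpha\gamma}\overline{C_{\beta\gamma}}+O_{L^2}(\varepsilon^{3/2}).\tag{7}$$
3. *If $s\le s^+$ and $s_\gamma=s^+_\gamma$, then for every $\alpha$,*
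$$\mathbb E|C_{\alpha\gamma}-C^+_{\alpha\gamma}|^2=O(1)\,\big(\mathbb EC_{\alpha\alpha}-\mathbb EC^+_{\alpha\alpha}\big)^{1/2}.$$

*Proof.* 1) Translation by $g\in G$ preserves the law of the experiment and multiplies $C_{\alpha\beta}$ by $\chi_{\alpha-\beta}(g)$. Average over $g$.

2) By Hoeffding's inequality, every unit linear form in $x$ has bounded moments. By Jensen's inequality, so do the posterior moments of such forms.

Let $f$ be a product of at most two such forms. As the gain of a real coefficient $\zeta$ increases, the filtering equation [24] gives
$$d\,\mathbb E[f\mid\mathcal F_t]=\operatorname{Cov}(f,\zeta\mid\mathcal F_t)\,d\widetilde W_t,$$
where $\widetilde W$ is a Brownian motion. The Burkholder–Davis–Gundy inequality gives the $O(\sqrt\varepsilon)$ bound. By the law of total covariance and Itô's isometry, the left side of (7) equals
$$\int_0^\varepsilon\sum_{\gamma\in\Lambda}\mathbb E\big[C^t_{\alpha\gamma}\overline{C^t_{\beta\gamma}}\mid\mathcal F\big]\,dt .$$
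The $O(\sqrt t)$ bound now gives (7).

3) Let $\Delta$ be the difference of the two posterior means of $\xi_\alpha$, so that $\mathbb E|\Delta|^2=\mathbb EC_{\alpha\alpha}-\mathbb EC^+_{\alpha\alpha}$. Let $\zeta$ be a real coefficient at frequency $\pm\gamma$. Both experiments observe it as $\sqrt{s_\gamma}\zeta+w$, with the same standard Gaussian $w$.

The derivative $\partial_w\Delta$ is $\sqrt{s_\gamma}$ times the difference of the two posterior covariances of $\xi_\alpha$ and $\zeta$. The second derivative is a bounded multiple of a difference of third cumulants, so it is bounded in $L^2$. Gaussian integration by parts gives
$$\mathbb E|\partial_w\Delta|^2=\mathbb E\big[\overline\Delta\,(w\,\partial_w\Delta-\partial_w^2\Delta)\big]=O(\|\Delta\|_2).$$
Finally, $\xi_\gamma$ is a combination of at most two such coefficients. ∎

### B. Proofs of Proposition 1 and Lemma 1

*Proof of Proposition 1.* Start with all gains equal to $a$, where the information is $NI(a)$. Replace them by independent copies of $S$, one block at a time.

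For the current block, let $v(t)$ be its mean squared error per coordinate when its gain is $t$, averaged over the other gains. A linear correction using an extra observation of gain $\varepsilon$ shows that
$$v(t+\varepsilon)\le\frac{v(t)}{1+\varepsilon v(t)}.\tag{8}$$
Thus $1/v(t)-t$ is positive and nondecreasing. This is the single-crossing property of [21].

With $b=1/v(a)-a$, we have $v(t)\le1/(b+t)$ for $t\ge a$, and the reverse inequality for $t\le a$. The replacement therefore changes the expected information, per coordinate of the block, by
$$\frac12\,\mathbb E\int_a^Sv(t)\,dt\le\frac12\,\mathbb E\log\frac{b+S}{b+a}\le\Gamma(a).$$
Sum over the blocks and minimize over $a$. ∎

*Proof of Lemma 1.* Write $\Sigma=T^{\mathsf T}T$ with $T$ upper triangular. Then
$$\mathcal I(\Sigma)=\sum_iI(x_i;Tx+w\mid x_{i+1},\dots,x_N)\ge\sum_iI(T_{ii}^2),$$
by keeping only the $i$th observation in the $i$th term.

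Substituting $b=\beta e^u$ gives
$$\Gamma(e^u)=\sup_{\beta>0}\frac12\,\mathbb E\log\frac{\beta+Se^{-u}}{\beta+1},$$
which is convex in $u$. By Weyl's inequalities [25], the numbers $\log T_{ii}^2$ are majorized by the logarithms of the eigenvalues of $\Sigma$. Hence $\sum_i\Gamma(T_{ii}^2)\le\operatorname{tr}\Gamma(\Sigma)$. Each $I(T_{ii}^2)+\Gamma(T_{ii}^2)$ is at least $\Psi_*$. ∎

### C. Proof of Lemma 2

The variables $Z_d^u$ have unit variance. Distinct members of a family have covariance $1-u$, and different families are independent. Gaussian interpolation gives
$$\frac d{du}\mathbb E\,\mathcal I=-\frac12\sum_{\substack{d\ne d'\\ f(d)=f(d')}}\mathbb E\,\partial_d\partial_{d'}\mathcal I,$$
where $\partial_d$ is the derivative in $Z_d^u$. Substituting (5) gives (3). ∎

### D. Proof of Proposition 2

Choose $\lambda$ uniformly in $[0,\kappa]$ and use the profile $a+\lambda$. Choose a regular cell $c$ of level $n$ uniformly. Among the other regular cells, let $c'=c'(c,\lambda)$ maximize
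$$\sum_{\omega\in c,\ \omega'\in c'}\mathbb E|C_{\omega\omega'}|^2$$
in the level-$n$ experiment.

Call a bounded nonnegative quantity *negligible* if its mean over these choices tends to zero as $n\to\infty$. Since cell sizes are bounded, it does not matter whether we average over cells or frequencies. Constants may depend on $X,\psi,\tau,a,\kappa$ and the tower.

**Step 1: Different children are nearly uncorrelated.** Fix $u_0\in(0,1)$, and also choose $u$ uniformly in $[u_0/2,u_0]$. Consider the experiment of Lemma 2 on $G_{n+1}$. Set the variables of the $2K$ children of $c$ and $c'$ equal to $\mathbf z\in\mathbb R^{2K}$, leaving the others random. Define
$$D(\mathbf z)=\sum\mathbb E|C_{\alpha\beta}|^2,$$
where the sum is over $\alpha,\beta$ in different children of $c$.

The integral of (3) over $u\in[0,1]$, divided by $|G_{n+1}|$, is $F_{n+1}(\tau,a+\lambda)-F_n(\tau,a+\lambda)$. Its mean over $\lambda$ tends to zero by dominated convergence. Both $\psi'$ and the joint density of the $2K$ variables are bounded below on compact sets. Hence the integral of $D$ over any ball is negligible.

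By Lemma 4(2), the functions $D$ are uniformly bounded and equicontinuous. So the supremum of $D$ over any ball is negligible.

**Step 2: Differentiating in a gain of $c'$.** Fix a child $d$ of $c'$. With the same range of $\alpha,\beta$, put
$$Q(\mathbf z)=\sum\mathbb E\Big|\sum_{\gamma\in d}C_{\alpha\gamma}\overline{C_{\beta\gamma}}\Big|^2 .$$
For $\mathbf z$ in a fixed ball and $\varepsilon$ small, raising the gain on $d$ by $\varepsilon$ gives a configuration $\mathbf z^\varepsilon$ in a slightly larger ball. By (7),
$$Q(\mathbf z)=O\big(\varepsilon^{-2}(D(\mathbf z)+D(\mathbf z^\varepsilon))+\varepsilon\big).$$
Let $n\to\infty$ and then $\varepsilon\to0$. The supremum of $Q$ over any ball is negligible.

**Step 3: Passing to $u=0$.** Give all children of $c$ the value $Z_c$, and all children of $c'$ the value $Z_{c'}$. Consider four experiments, in which each child of any other cell $e$ receives, respectively:

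- its interpolated value;
- the parent's value $Z_e$;
- the minimum $Z_e^-$ of $Z_e$ and the interpolated values of all children of $e$;
- the corresponding maximum $Z_e^+$.

The second is the experiment at $u=0$. The gains of the first two lie between those of the last two. Let $V$ be the difference of the mean squared errors of the last two experiments, summed over $\pi^{-1}c$.

We claim that the mean of $V$ is $O(\sqrt{u_0})$. Using the minimum and maximum also on $c$ and $c'$ can only increase $V$. The two resulting experiments do not depend on $c$ or $c'$. Since $\mathbb E(Z_e^+-Z_e^-)=O(\sqrt{u_0})$, (4) shows that their normalized informations differ by $O(\sqrt{u_0})$ for every $\lambda$. The $\lambda$-derivative of each is $(1-\tau)/2$ times its normalized mean squared error. Integrating over $\lambda$ proves the claim.

All four experiments have the same gains on $\pi^{-1}(c\cup c')$. Apply Lemma 4(3), conditionally on the gains, to compare each of the first two with the third. For $\alpha\in\pi^{-1}c$ and $\gamma\in\pi^{-1}(c\cup c')$, the entries $C_{\alpha\gamma}$ of the first two experiments differ by $O(u_0^{1/4})$ in mean square.

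These entries are bounded in every $L^p$. By Steps 1 and 2, $D$ and $Q$, averaged over $(Z_c,Z_{c'})$, are negligible in the first experiment. Letting $n\to\infty$ and then $u_0\to0$ shows that they are negligible at $u=0$.

**Step 4: Comparing the independent copies.** At $u=0$, formula (1) applies. Given $\mathbf Z$, the matrices $C^j$ are independent copies of the level-$n$ covariance. Fix $\omega\in c$ and a lift $\alpha$ of $\omega$. Fourier inversion on $G_{n+1}/G_n$ gives
$$P^j_\gamma:=\overline{\chi_\alpha(g_j)}\chi_\gamma(g_j)\,C^j_{\omega,\pi\gamma}=\sum_{\theta\in\ker\pi}\chi_\theta(g_j)\,C_{\alpha+\theta,\gamma}.\tag{9}$$
The frequencies $\alpha+\theta$ lie in different children of $c$.

First let $\gamma$ lie in the same child as $\alpha$. Since $D$ is negligible, all terms with $\theta\ne0$ in (9) are negligible in mean square. So is $P^j_\gamma-P^k_\gamma$ for $j\neq k$. Conditional independence shows that, at level $n$,
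$$\sum_{\omega,\omega'\in c}\mathbb E\operatorname{Var}(C_{\omega\omega'}\mid\mathbf Z)\quad\text{is negligible.}\tag{10}$$

Next put $T_{jk}=\sum_{\gamma\in d}P^j_\gamma\overline{P^k_\gamma}$ and expand it using (9). Since $Q$ is negligible, only terms with equal values of $\theta$ matter. Their sum depends only on $j-k$.

As $K\ge4$, there are four distinct cosets $j,k,l,m$ with $j-k=l-m$. Thus $\mathbb E|T_{jk}-T_{lm}|^2$ is negligible. Given $\mathbf Z$, these two variables are independent, and they are centered by Lemma 4(1). Hence $\mathbb E|T_{jk}|^2$ is negligible.

Because $\pi$ maps $d$ bijectively onto $c'$, the second identity of Lemma 4(1) gives
$$\mathbb E[|T_{jk}|^2\mid\mathbf Z]=\sum_{\omega'\in c'}\big(\mathbb E[|C_{\omega\omega'}|^2\mid\mathbf Z]\big)^2 .$$
By the choice of $c'$, we conclude that at level $n$
$$\max_{e\ne c}\ \sum_{\omega\in c,\ \omega'\in e}\mathbb E|C_{\omega\omega'}|^2\quad\text{is negligible,}\tag{11}$$
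where for now $e$ ranges over regular cells.

To include the others, note that (5) gives, for every $\omega$ and every value of $\mathbf Z$,
$$(1-\tau)\int_0^\kappa\sum_{\omega'}\mathbb E[|C_{\omega\omega'}|^2\mid\mathbf Z]\,d\lambda\le\operatorname{Var}X.\tag{12}$$
Apply this to the boundedly many frequencies in irregular cells. They contribute $O(1/|G_n|)$ to the mean of (11).

**Step 5: Removing the dependence on the other gains.** Fix $z\in\mathbb R$, condition on $Z_c=z$, and take $\omega\in c$. View $f=\mathbb E[C_{\omega\omega}\mid\mathbf Z]$ as a function of the other variables. Its derivatives
$$\partial_ef=-\tau\psi'(Z_e)\sum_{\omega'\in e}\mathbb E[|C_{\omega\omega'}|^2\mid\mathbf Z]$$
are uniformly bounded. Put $\iota_e=\mathbb E|\partial_ef|$. By (11) and equicontinuity in $z$, $\max_e\iota_e$ is negligible. By (12), $\sum_e\iota_e$ has bounded mean.

We use the Gaussian form of Talagrand's influence argument [23]. For the Ornstein–Uhlenbeck semigroup $U_t$, the variance identity and hypercontractivity give
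$$\operatorname{Var}f=\int_0^\infty e^{-t}\sum_e\|U_{t/2}\,\partial_ef\|_2^2\,dt\le\int_0^\infty e^{-t}\sum_e\|\partial_ef\|_{1+\exp(-t)}^2\,dt .$$
Boundedness of the derivatives then yields
$$\operatorname{Var}f=O(1)\Big(\sum_e\iota_e\Big)\int_0^\infty e^{-t}\big(\max_e\iota_e\big)^{\tanh(t/2)}\,dt .$$
The right side tends to zero in probability. Since $f$ is bounded, $\operatorname{Var}f$ is negligible.

Off-diagonal entries have zero mean given $\mathbf Z$. Together with (10) and dominated convergence in $z$, this shows that
$$\epsilon_\omega(z):=\sum_{\omega'\in c(\omega)}\operatorname{Var}(C_{\omega\omega'}\mid Z_{c(\omega)}=z)$$
satisfies $\int_0^\kappa\langle\mathbb E\epsilon_\omega(Z)\rangle\,d\lambda\to0$. Choose $\lambda_n$ along which the integrand tends to zero.

**Step 6: Integration.** By (5) and Lemma 4(1),
$$v_\omega'=-\tau\psi'\,(v_\omega^2+\epsilon_\omega),\qquad\text{so}\qquad\Big(\frac1{v_\omega}-\tau\psi\Big)'=\frac{\tau\psi'\epsilon_\omega}{v_\omega^2}.$$
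By (6), $v_\omega$ is bounded above and away from zero, and
$$b_\omega:=1/v_\omega(0)-(1-\tau)a_\omega-\tau\psi(0)\ge0 .$$
Integrate from $0$ to $z$, for $z$ in a compact interval. This proves the assertion restricted to that interval. The remaining Gaussian tail is uniformly small. ∎

### E. Proof of Proposition 3

**Step 1: An interpolating potential.** For a number $a>0$, let $S_{\tau,a}=(1-\tau)a+\tau S$ and
$$\Gamma(\tau,a)=\max_{b\in[0,\infty]}\gamma(b),\qquad\gamma(b)=\frac12\,\mathbb E\log\frac{b+S}{b+S_{\tau,a}},$$
with $\gamma(\infty)=0$. Thus $\Gamma(0,a)=\Gamma(a)$ and $\Gamma(1,a)=0$.

For $\tau<1$ the maximizer $b^*$ is unique. Indeed, the function $p(t)=\mathbb P(S>t)-\mathbb P(S_{\tau,a}>t)$ is nonpositive for $t<a$, nonnegative for $t>a$, and not almost everywhere zero. Consequently
$$(b+a)^2\gamma'(b)=-\frac12\int p(t)\Big(\frac{b+a}{b+t}\Big)^2dt$$
is strictly decreasing in $b$. By the envelope theorem, $\Gamma$ is continuously differentiable for $\tau<1$, with
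$$\partial_a\Gamma=-\frac{1-\tau}2\,\mathbb E\frac1{b^*+S_{\tau,a}},\qquad\partial_\tau\Gamma=-\frac12\,\mathbb E\frac{S-a}{b^*+S_{\tau,a}}.\tag{13}$$

Taking the infimum over profiles of all levels, define
$$\Theta(\tau)=\inf_a\big\{F(\tau,a)+\langle\Gamma(\tau,a_\omega)\rangle\big\}.$$
Clipping a profile to $J=[\inf\psi,\sup\psi]$ does not increase this objective. Below $J$ we have $b^*=0$, and (5), (6) and (13) show that raising $a_\omega$ cannot increase it. Above $J$ we have $\Gamma=0$, while $F$ is nondecreasing.

We may therefore restrict to profiles with values in $J$. For these the objective is uniformly Lipschitz in $\tau$, so $\Theta$ is continuous. Lemma 1 gives $\Theta(0)\ge\Psi_*$, and $\Theta(1)=\lim_nF_n(1,a)$. It remains to prove that $\Theta$ is nondecreasing.

**Step 2: The gradient at a near-minimizer.** Fix $\tau\in(0,1)$ and a small $\kappa>0$. Choose a profile $a$ with values in $J$ whose objective is within $\kappa^2$ of $\Theta(\tau)$. In this step and the next, $o(\cdot)$ refers to $\kappa\to0$, and the estimates hold for all $n$ large enough in terms of $\kappa$. We suppress $\tau$ when it is fixed.

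Put $g_\omega=-\partial_a\Gamma(\tau,a_\omega)$. Let $h$ be an even function of any level with $|h|\le2\kappa$. Near-minimality gives
$$F(a+h)\ge F(a)+\langle gh\rangle-o(\kappa).$$
Concavity gives $F(a+h)\le2F(a)-F(a-h)$. Hence, uniformly in $h$,
$$F(a+h)=F(a)+\langle gh\rangle+o(\kappa).\tag{14}$$

Let $m_\omega(a')=\frac{1-\tau}2\mathbb EC_{\omega\omega}$ be the gradient of $F_n$ at $a'$. It decreases when $a'$ increases. At the five profiles $a$, $a\pm\kappa$ and $a\pm2\kappa$, we have $F_n\ge F-\kappa^2$ for large $n$. Concavity and (14) then give
$$\langle m(a-\kappa)\rangle\le\langle g\rangle+o(1),\qquad\langle m(a+\kappa)\rangle\ge\langle g\rangle-o(1).$$
By monotonicity, all gradients $m(a+h)$ with $|h|\le\kappa$ are within $o(1)$ of each other in mean absolute value.

Let $\lambda_n$ be given by Proposition 2, and put $m=m(a+\lambda_n)$. For even $h$ of level $n$ with $|h|\le\kappa$,
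$$\langle mh\rangle-o(\kappa)\le F_n(a+h)-F_n(a)\le F(a+h)-F(a)+\kappa^2\le\langle gh\rangle+o(\kappa).$$
The middle inequality uses $F_n\le F$. Choosing $h=\kappa\operatorname{sign}(m-g)$ yields
$$\langle|m-g|\rangle=o(1).\tag{15}$$

**Step 3: The derivatives in $\tau$ cancel.** Let $b_\omega^*$ be the maximizer for $(\tau,a_\omega)$. By Proposition 2, (13) and (15),
$$\Big\langle\Big|\mathbb E\Big[\frac1{b_\omega+S_{\tau,a_\omega}}-\frac1{b_\omega^*+S_{\tau,a_\omega}}\Big]\Big|\Big\rangle=o(1).$$
For each $\omega$, the difference inside the expectation has constant sign. Therefore
$$\Big\langle\mathbb E\Big|v_\omega(Z)-\frac1{b^*_\omega+S_{\tau,a_\omega}}\Big|\Big\rangle=o(1).$$
It follows from (5) and (13) that
$$\partial_\tau F_n(\tau,a+\lambda_n)=\tfrac12\big\langle\mathbb E[(S-a_\omega-\lambda_n)v_\omega(Z)]\big\rangle=-\langle\partial_\tau\Gamma(\tau,a_\omega)\rangle+o(1).$$

The gains are affine in $\tau$, so $F_n$ is concave in $\tau$. Removing the shift $\lambda_n$ changes $F_n$ by $O(\kappa)$. Thus, for $0<\varepsilon<\tau$,
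$$F(\tau-\varepsilon,a)\le F(\tau,a)+\varepsilon\langle\partial_\tau\Gamma(\tau,a_\omega)\rangle+o(1).$$
Add the first-order expansion of $\Gamma(\tau-\varepsilon,a_\omega)$, which is uniform over $J$, and let $\kappa\to0$ before $\varepsilon\to0$. We obtain
$$\liminf_{\varepsilon\downarrow0}\frac{\Theta(\tau)-\Theta(\tau-\varepsilon)}\varepsilon\ge0 .$$
A continuous function with this property at every $\tau\in(0,1)$ is nondecreasing. ∎

### F. Proofs of Lemma 3 and Theorem 3

*Proof of Lemma 3.* We may assume $B$ is large. Put $M=BL$ and $D=\lceil\sqrt B\rceil L$. Let $\tilde q$ be the Fejér mean of $q$ of order $D$, so that $0\le\tilde q\le s_+$.

The Fejér kernel has mass $O(1/(Dt))$ outside $[-t,t]$. Hence $|q-\tilde q|=O(B^{-1/4})$ at distance at least $B^{-1/4}/L$ from the jumps. On a grid of at least $M$ equally spaced points, the remaining points form a fraction $O(B^{-1/4})$. By (4), replacing $q$ by $\tilde q$ changes both normalized informations by $O(B^{-1/4})$.

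The new circulant matrices $\tilde\Sigma_N$ and $\tilde\Sigma_M$ have bandwidth at most $D$ and the same coefficients. Compare $\tilde\Sigma_N$ with the direct sum of $\lfloor N/M\rfloor$ copies of $\tilde\Sigma_M$, padded with zeros. The difference has norm at most $s_+$ and at most $2DN/M+M$ nonzero rows. Information is additive over the direct sum, so (4) finishes the proof. ∎

*Proof of Theorem 3.* Assume (A) first. Proposition 1 gives the upper bound. By Lemma 2 and the block decomposition in Section IV, the normalized information of a group is at least that of any subgroup.

From any sequence of groups with orders tending to infinity, we can extract a subsequence of one of two types.

- The exponents are bounded, and the groups contain $\mathbb Z_p^{2n}$ for a fixed prime $p$, with $n\to\infty$. Proposition 3 gives the lower bound.
- The groups contain cyclic subgroups whose orders tend to infinity. It then suffices to treat $\mathbb Z_N$.

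For $\mathbb Z_N$, fix an odd $B$ and $L=4^n$. Round each $\omega/N$ to the nearest $k/L$, breaking ties symmetrically. Give a common gain to all frequencies with the same $\{k,-k\}$. By Lemma 2, this does not increase the expected information. By Lemma 3 and bounded convergence, the lower limit of the normalized information is at least $F_n(1,a)-O(B^{-1/4})$, where $F_n$ belongs to the second tower of Example 3. Let $n\to\infty$, apply Proposition 3, and let $B\to\infty$.

We now remove (A). A bounded $S\ge0$ can be written as $\psi_0(Z)$ with $\psi_0$ nondecreasing. For a smooth probability density $\eta$ supported in $[0,1]$, set
$$\psi_k(z)=\int\psi_0(z+t/k)\,\eta(t)\,dt+\frac{2+\tanh z}k .$$
These functions satisfy (A), dominate $\psi_0$, and converge to it in Gaussian $L^1$. Domination can only increase $\Psi_*$. By (4), the normalized information changes by a quantity tending to zero uniformly in $G$. This proves the theorem for bounded sources, since centering does not affect information.

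Finally, write $X=X'+X''$ with $X''=\lfloor X\rfloor\mathbf 1\{|\lfloor X\rfloor|>k\}$. Then $X'$ is bounded. The logarithmic moment gives $H(\lfloor X\rfloor)<\infty$, so $H(X'')\to0$ as $k\to\infty$.

Adding a discrete random vector, even a dependent one, changes differential entropy by at most the entropy of that vector. Replacing $X$ by $X'$ therefore changes $\mathcal I(\Sigma)/N$ and every $I(a)$ by at most $H(X'')$. Let $k\to\infty$. ∎

### G. Proofs of Theorem 1 and Corollary 1

*Proof of Theorem 1.* Let $S$ equal $s=\sigma^{-2}$ with probability $\delta$, and zero otherwise. Put $r=\sigma^2a$. For $r<\delta$, the supremum defining $\Gamma(a)$ is attained at
$$b=\frac{(1-\delta)a}{\delta-r},$$
and equals $\frac12\mathrm{kl}(\delta\|r)$. For $r\ge\delta$ it is zero, by Jensen's inequality. Both $I+\Gamma$ and $\Psi_\sigma$ are nondecreasing for $r\ge\delta$. Theorem 3 gives part 1.

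For part 2, assume $X$ centered. Let $\bar v(t)$ be the average over $\omega$ of the mean squared error of $\xi_\omega$ when the gain of its own pair is set to $t$. Then
$$\partial_si_G=\frac\delta2\bar v(s),\qquad\partial_\delta i_G=\frac12\int_0^s\bar v(t)\,dt,\qquad R_G=(1-\delta)\bar v(0)+\delta\bar v(s).$$
Errors decrease when gains increase, so $i_G$ and its limit are separately concave in $s$ and $\delta$.

Every minimizer of $\Psi_\sigma$ has $r<\delta$. At such a point,
$$\partial_s\Psi_\sigma=\frac\delta{2(b+s)},\qquad\partial_\delta\Psi_\sigma=\frac12\log\frac{b+s}b .$$
Distinct minimizers give distinct values of $b$, hence a corner of the limit in each variable. A concave function has at most countably many corners.

At a unique minimizer, the limit has the two displayed derivatives. Concavity implies that the derivatives of $i_G$ converge to them:
$$\bar v(s)\to\frac1{b+s},\qquad\int_0^s\bar v(t)\,dt\to\int_0^s\frac{dt}{b+t}.$$
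Inequality (8) holds for $\bar v$ by Jensen's inequality. The first limit therefore gives $\liminf\bar v(t)\ge1/(b+t)$ for $t\le s$. The second limit and monotonicity force $\bar v(t)\to1/(b+t)$ for $0<t<s$.

To reach $t=0$, split $X$ into a bounded centered part and a centered part with small variance. This shows that the variables $|\xi_\omega|^2$ are uniformly integrable. Raising the gain of one pair from $0$ to $t$ adds at most $t\operatorname{Var}X$ to the information. By Pinsker's inequality, it changes the posterior mean of $\xi_\omega\mathbf 1\{|\xi_\omega|\le k\}$ by at most $2k^2t\operatorname{Var}X$ in mean square. Thus $\bar v$ is continuous at zero uniformly in $G$, and $\bar v(0)\to1/b$.

Stationarity in $b$ and in $a$ now gives
$$R_G\to\frac{1-\delta}b+\frac\delta{b+s}=\frac1{a_\sigma+b}=\mathrm{mmse}(a_\sigma).\qquad∎$$

*Proof of Corollary 1.* Up to a term independent of $a$,
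$$\Psi_\sigma(a)=\Psi_0(a)-\tfrac{1-\delta}2\log(1-\sigma^2a).\tag{16}$$
Both minimizers lie in $(0,\delta/\sigma^2)$. On this interval, the Gaussian potential minus (16) has derivative
$$\frac{\sigma^2}2\Big(1-\frac{1-\delta}{1-\sigma^2a}\Big)>0 .$$
Hence $a_\sigma\ge a_\sigma^{\rm g}$. Equality is impossible, since the two potentials have no common stationary point. The function $\mathrm{mmse}$ is strictly decreasing. ∎

### H. Proof of Theorem 2

*Part 1.* Write $h$ for differential entropy. Since $I(a)\ge h(X)+\frac12\log\frac a{2\pi e}$ and $\delta<1$, the function $\Psi_0$ tends to infinity at both ends of $(0,\infty)$. Its minimum is concave in $\delta$, and distinct minimizers give distinct slopes. This proves uniqueness outside a countable set. Stationarity gives $\mathrm{mmse}(a_0)=\delta/a_0$.

The second term of (16) is nonnegative and vanishes locally uniformly as $\sigma\to0$. So does $\sigma^2a/2$. Thus the minimizers of both noisy potentials converge to $a_0$. Removing noise cannot increase the risk. Applying Theorem 1 along nonexceptional $\sigma\to0$ gives $\limsup R_G\le\delta/a_0$ at $\sigma=0$.

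For the reverse inequality, let $w$ be standard Gaussian in $\mathbb R^N$. For every fixed $\Phi$, data processing gives
$$0\le h(\Phi(x+\sigma w))-h(\Phi x)=I(w;\Phi(x+\sigma w))\le N\,[h(X+\sigma W)-h(X)].$$
The last bracket tends to zero with $\sigma$, by upper semicontinuity of entropy under convergence in mean square. We can therefore exchange the limits $N\to\infty$ and $\sigma\to0$ in Theorem 1(1). For every $\delta\in(0,1)$,
$$\frac{h(\Phi x\mid\Phi)}N\to\min\Psi_0+\tfrac12\big[\delta\log(2\pi e\delta)+(1-\delta)\log(1-\delta)\big].$$

The $\delta$-derivative of the left side is $1/N$ times the sum, over all pairs, of the conditional entropy of the pair's coefficients given the other selected coefficients. It decreases with $\delta$. It therefore converges to the derivative of the right side, which is
$$\frac12\log\frac{2\pi e\,\delta}{(1-\delta)a_0}.$$
By the Gaussian entropy bound and Jensen's inequality, it is at most $\frac12\log(2\pi e\,\bar v(0))$, where $\bar v(0)$ now refers to noiseless observations. Since $R_G=(1-\delta)\bar v(0)$, we obtain $\liminf R_G\ge\delta/a_0$.

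*Part 2.* Here $\Psi_0$ is unbounded below, but is bounded below on each interval $(0,A]$. By (16), all minimizers of $\Psi_\sigma$ tend to infinity as $\sigma\to0$. Apply Theorem 1, the bound $\mathrm{mmse}(a)\le1/a$, and monotonicity of the risk in $\sigma$. ∎
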